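# Beyond n^{1/5}: a power improvement in the Ramsey theorem for planar convex sets

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider a family of $n$ nonempty convex sets in the plane. Let $\nu$ be the largest number of pairwise disjoint members and $\omega$ the largest number of pairwise intersecting members. In 1994, Larman, Matoušek, Pach and Törőcsik [4] covered the disjoint pairs by four partial orders and deduced that
$$n\le \nu^4\omega .$$
Hence some $n^{1/5}$ members are pairwise disjoint or pairwise intersecting.

To my knowledge, the exponent $1/5$ has never been improved, even for segments. Pach and Tomon [6] improved the bound to $((2+o(1))n)^{1/5}$. Pach, Tardos and Tóth [5] extended the exponent $1/5$ to segments in $\mathbb R^d$. The best construction, due to Kynčl [3], has no such subfamily larger than about $n^{0.405}$.

The factor $\nu^4$ is optimal in more general settings. It is optimal up to a constant for $x$-monotone curves [6], and exactly optimal for unions of four comparability graphs [1]. For convex sets we obtain a power saving.

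**Theorem 1.** There are absolute constants $\varepsilon>0$ and $C$ such that every family of $n$ convex sets in the plane satisfies
$$n\le C\,\nu^{4-\varepsilon}\,\omega\,\log^2(2n).$$

**Corollary 2.** There is $\delta>0$ such that the following hold.

1. Any $n$ convex sets in the plane include $\Omega(n^{1/5+\delta})$ that are pairwise disjoint or pairwise intersecting.
2. The same holds for $n$ segments in $\mathbb R^d$, for every $d$.
3. The disjointness graph of $n$ planar convex sets has chromatic number $O(\nu^{4-\varepsilon}\log^3(2n))$.

Part 1 is immediate. Part 2 follows from [5, Theorem 4], which transfers any planar exponent $\beta\le 1/4$ for segments to all dimensions. Part 3 follows by repeatedly removing a largest pairwise intersecting subfamily.

The proof uses compactness and gives no numerical value of $\varepsilon$. I do not know whether the logarithms can be removed.

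**Outline.** If the exponent 4 were essentially optimal, a typical member of an extremal family would lie on a nearly longest chain in each of four directions (Section 3). Extremality forces many intersections between these chains (Section 4). Convexity and a mass transport argument then show that two sets on a chain bound a wedge, and that this wedge produces a much thinner wedge of the same kind (Sections 5 and 6). Iterating yields too many pairwise disjoint sets (Section 7). The four directions are those of [4], and our labels resemble those used in [6].

## 2. Reduction to flat families

We may assume the sets are compact, by replacing each with the convex hull of finitely many of its points that witness all its intersections.

There is a vertical line such that the sets strictly to its left include at most $\nu/2$ pairwise disjoint ones, and likewise on the right. Recurse on both sides. Since $\sum_j2^j(\nu/2^j)^{4-\varepsilon}\le 2\nu^{4-\varepsilon}$ for $\varepsilon\le1$, it suffices to treat families whose members all meet the $y$-axis.

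After a slight thickening, each member $s$ has projection $[-l_s,r_s]$ with $l_s,r_s>0$, the $l_s$ are distinct, and the $r_s$ are distinct. We say that $s$ is *longer on the left* than $t$ if $l_s>l_t$, and similarly on the right. A pair is *staggered* if neither projection contains the other. "To the left of $s$" means to the left of its projection.

Call the family **$\eta$-flat** if it is divided into *groups* with properties (F1)–(F3) below.

**(F1)** Every staggered pair lies in one group.

**(F2)** Each group has projective coordinates, preserving vertical lines and both orientations, in which every member $s$ has projection $[-\ell_s,1+\rho_s]$ with $0\le \ell_s,\rho_s\le\eta$.

In these coordinates, the *core* $f_s$ is the affine function whose graph joins a fixed leftmost and a fixed rightmost point of $s$. The *thickness* $\theta_s$ is the largest vertical distance from a point of $s$ to this graph. Put
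$$\|f\|=|f(0)|+|f(1)|,\qquad |st|=\|f_s-f_t\|,\qquad B(s)=\{f:\|f-f_s\|\le4\theta_s\}.$$

**(F3)** Within a group, no ball $B(s)$ contains two disjoint balls $B(s'),B(s'')$.

**Lemma 3.** For $0<\eta<1$, the family splits into $O_\eta(\log^2(2n))$ families that are $\eta$-flat.

*Proof.* Put $\xi=\eta/10$. To each set with $l_s/r_s\ge\xi^{-2}$ assign the interval $[r_s/\xi,\xi l_s]$. Take a median of the endpoints of these intervals, make the intervals containing it into a group, and recurse on both sides. The groups at one depth form a class, so there are $O(\log 2n)$ classes. Staggered sets have intersecting intervals, which gives (F1) in each class.

For (F2), scale the common point of a group to $1$ and apply $(x,y)\mapsto(1/(1-x),\,y/(1-x))$. Left ends go into $(0,\xi)$ and right ends into $(1,1+2\xi)$. An affine map now gives (F2). The sets with $r_s/l_s\ge\xi^{-2}$ are treated symmetrically.

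Group the remaining sets by $(i,j)=(\lfloor\xi^{-1}\ln l_s\rfloor,\lfloor\xi^{-1}\ln r_s\rfloor)$, and form classes according to $i-j$. These $O_\eta(1)$ classes satisfy (F1) and (F2).

Finally, let $n(s)$ count the members of the group of $s$ whose cores lie in $B(s)$. Refining each class according to $\lfloor\log_2 n(s)\rfloor$ gives (F3). ∎

## 3. Extremal weights and arms

Write $s\prec t$ if $s,t$ are disjoint and $s$ is below $t$. Such a pair has one of four *types*:

| type | on the left, $t$ is | on the right, $t$ is |
|---|---|---|
| $a$ | longer | longer |
| $b$ | shorter | shorter |
| $c$ | shorter | longer |
| $d$ | longer | shorter |

A *stack* is a set of pairwise disjoint members, ordered by $\prec$. It is a *$\tau$-stack* if:

- its longest member on the left is the top one when $\tau\in\{a,d\}$, and the bottom one otherwise;
- its longest member on the right is the top one when $\tau\in\{a,c\}$, and the bottom one otherwise.

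If the top $z$ of one $\tau$-stack is the bottom of another, their union is a $\tau$-stack. Indeed, for $s$ in the first and $t$ in the second, the projection of $z$ contains the common part of the projections of $s$ and $t$.

For weights $g\ge0$, let $K(g)$ be the largest weight of a $\tau$-stack, over all four types. Define the *label* $h_\tau(s)$ as the largest weight of a $\tau$-stack with top $s$. For a $\tau$-stack $J$ with bottom $s$ and top $t$, gluing gives
$$g(J)\le h_\tau(t)-h_\tau(s)+g(s).\tag{1}$$
In particular, disjoint members have disjoint boxes $\prod_\tau(h_\tau(s)-g(s),\,h_\tau(s)]$. Comparing volumes gives
$$\sum_s g(s)^4\le \omega K(g)^4.\tag{2}$$

**Proposition 4.** There is an integer $N\ge2$ such that, in every $1/N$-flat family, $K(g)\le1$ implies $\sum_s g(s)^{4-1/N}\le N\omega$.

Taking $g\equiv1/\nu$ and using Lemma 3 gives Theorem 1.

**For the rest of the paper, suppose that Proposition 4 is false.** For each large $N$ take a counterexample, and put $\lambda=4-1/N$. Choose $g$ to maximize $V=\sum g^\lambda$ subject to $K(g)\le1$. Then $V>N\omega$, and
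$$\sum \tilde g^{\lambda}\le V K(\tilde g)^{\lambda}\quad\text{for all weights }\tilde g.\tag{3}$$

Put $\mu=g^\lambda/V$. By (2), the members with $g>N^{-2}$ have total $\mu$-measure at most $3/N$. Delete them and the members of weight zero, and compute the labels in what remains.

A *$\tau$-tube* is obtained by confining each of the three labels other than $h_\tau$ to an interval $((i-1)/N,\,i/N]$. There are $N^3$ such tubes. By (1), stacks of the other three types inside a $\tau$-tube have weight at most $1/N+N^{-2}$.

A **$\tau$-arm** is a $\tau$-stack inside one $\tau$-tube that is glued from $\tau$-stacks, called *blocks*, each of weight in $(1/N,3/N]$. The ends of the blocks are its *joints*. We also allow arms with no block. An arm has at most $N+3$ joints.

**Lemma 5.** For each $\tau$:

(i) Every subfamily $Z$ contains a $\tau$-arm of weight at least $\mu(Z)-O(\log N/N)$.

(ii) There is a random $\tau$-arm $A$, with at least $N-5\sqrt N$ joints in expectation, such that for every member $s$ and every subfamily $Z$,
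$$\Pr(s\text{ is a joint})\le N\mu(s),\qquad \mathbb E\,g(A\cap Z)\le4\mu(Z)+O(\log N/\sqrt N).$$

*Proof.* Let $\psi$ be a function on the family with values in $\{0\}\cup[1/2,1]$, and work within its support. In each tube, put $s<t$ if the tube contains a $\tau$-stack from $s$ to $t$ of $\psi g$-weight greater than $1/N$. This is a partial order. By (3), each antichain has $\psi^\lambda\mu$-weight at most $W=(1/N+N^{-2})^\lambda$.

By the weighted form of Dilworth's theorem, $\psi^\lambda\mu$ restricted to the tube is a nonnegative combination of chains with total coefficient at most $W$. Combining all tubes gives a random chain that contains each $s$ with probability $\psi(s)^\lambda\mu(s)/(N^3W)$. Note that $1\le N^4W\le 1+O(\log N/N)$.

Between consecutive members of the chain insert witnessing stacks, trimmed to $\psi g$-weight in $(1/N,1/N+N^{-2}]$. This gives a random arm with
$$\mathbb E\,(\psi g)(A)\ge\sum\psi^\lambda\mu-O(\log N/N).$$
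Taking $\psi=1_Z$ proves (i).

For (ii), take $\psi=1-\phi/\sqrt N$, where $0\le\phi\le1$. The two conditions on joints hold. Since $g(A)\le1$, the last inequality gives
$$\mathbb E\,(\phi g)(A)\le4\sum\phi\mu+O(\log N/\sqrt N).$$
The distributions satisfying the two conditions on joints form a compact convex set. By the minimax theorem, one of them satisfies this inequality for all $\phi$. ∎

**Lemma 6.** Let $s$ lie on a $\tau$-arm. Consider the members between $s$ and the end of the arm that is longest on the left. Those shorter than $s$ on the left have total weight $O(1/N)$. The same holds with "right" in place of "left".

*Proof.* By reflection, it suffices to prove the first statement for $\tau\in\{a,d\}$. Let $z$ be the first joint at or above $s$. It suffices to bound the weight of the set $Y$ of members above $z$ that are shorter than $z$ on the left.

If $\tau=d$, then $Y\cup\{z\}$ is a $b$-stack. If $\tau=a$, let $y\in Y\cup\{z\}$ be longest on the right, and let $z'$ be the first joint at or above $y$. The part of $Y\cup\{z\}$ up to $y$ is a $c$-stack. The part of $Y$ above $z'$ forms a $b$-stack with $z'$. The rest lies in one block. Each of these has weight $O(1/N)$. ∎

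## 4. Passing to the limit

### Conventions

Take the ultraproduct of these examples along a nonprincipal ultrafilter. Now $N$ is infinite and $\eta=1/N$ is infinitesimal. "Real" means standard real. We write $x\ll y$ or $x=o(y)$ when $x/y$ is infinitesimal, and $O(\cdot)$ hides a real constant.

Probabilities and weights of sets now mean Loeb measures, so infinitesimal errors in them are ignored. We use two standard facts [2]: a measurable set of finite measure is approximated from inside by internal sets, and Fubini's theorem holds. All events below arise from internal sets by countably many operations, because real parameters can be restricted to rationals.

**Multiply $g$ and all labels by $T=N^{1/8}$.** Members, blocks and the exceptional sets in Lemma 6 still have infinitesimal weight. On a $\tau$-arm, each label other than $h_\tau$ varies only infinitesimally.

Call a member $z$ of a $\tau$-arm *regular* if it forms a pair of type $\tau$ with almost every member of the arm. By Lemma 6, all joints are regular. So is almost every member, since the exceptional pairs have total weight $O(T^2/N)$. By (F1), all joints and almost all members of a $c$-arm or $d$-arm lie in one group. We ignore its other members.

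By choosing regular members near the two ends of a subset, we obtain:

> **Trimming.** An internal subset of a $\tau$-arm of finite weight can be made a $\tau$-stack by discarding an arbitrarily small real weight.

By (1), the weight of such a subset is therefore at most the variation of $h_\tau$ on it.

For $z$ on a given $\tau$-arm and real $t>0$, the *half-arm* $\tau^+(z,t)$ consists of the members $s$ above $z$ that form a pair of type $\tau$ with $z$ and satisfy $|h_\tau(s)-h_\tau(z)|\le t$. Define $\tau^-(z,t)$ in the same way below $z$.

Call an arm *full* if it has at least $N-N^{3/4}$ joints. On a full arm, the weight and the label difference between joints $i$ steps apart are both $iT/N+o(1)$. Indeed, each step contributes at least $T(1/N-N^{-2})$ to both, and both totals are at most $T$.

The *position* of a member relative to $z$ is the standard part of the signed weight between them. For regular members it agrees with the difference in $h_\tau$. Write $z^u$ for a joint at position $u$. If $z$ is regular and infinitely far from the ends of a full arm, we call it *interior*. In that case $\tau^\pm(z,t)$ has weight $t$, and positions on it are uniformly distributed.

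Lemma 5 gives three properties.

**(P1) Stationarity.** Draw $z$ according to $\mu$. For each $\tau$, draw the arm of Lemma 5(ii), conditioned on having $z$ as a joint. Call this a *star*. Up to infinitesimal total variation, each pair (arm, $z$) is distributed as a random arm with a uniformly random joint. So almost surely all four arms are full and $z$ is interior. If we move the centre a fixed real distance along one arm and redraw the other three arms, we get a star with the same law.

**(P2) Weighted roots.** On the $\tau$-arm of a star, choose a member between $z$ and $z^1$ with probability proportional to its weight. This *weighted root* lies in any measurable set $Z$ with probability at most $4\mu(Z)$.

**(P3) Arms in subsets.** Let $Z$ be internal with $\mu(Z)>0$, and let $t>0$ be real. Some $\tau$-arm in $Z$ has an internal subset of positive finite weight on which $h_\tau$ varies by at most $t$.

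This setting is invariant under horizontal and vertical reflections, which permute the types and may reverse the signs of the labels.

### Two consequences

All our contradictions will come from the following bound.

**Lemma 7.** If every label varies by at most a real number $R$ on an internal stack $J$, then $g(J)\le1280R$.

*Proof.* Split $J$ into five consecutive parts of equal weight. For each two parts, and for each of left and right, halve both parts at their medians so that one part becomes entirely longer than the other. Each part is halved eight times and retains weight $g(J)/1280$. Any two parts are now related by a single type.

If some two parts are related by $a$ or $b$, then one of them, together with one member of the other, is a stack of that type. Otherwise, by the Erdős–Szekeres theorem, three parts are pairwise related by the same type $\tau\in\{c,d\}$. The middle part, together with one member of each outer part, is then a $\tau$-stack. Apply (1). ∎

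The half-arms $d^+$ and $c^-$ consist of sets longer than $z$ on the left. Call them *left half-arms*, and call $c^+$ and $d^-$ *right half-arms*. There is one of each above $z$, and one of each below $z$.

Suppose $q$ is on the left half-arm above $z$ and $p$ is on the right half-arm above $z$. They are **linked** if some line passes strictly below $z$, meets $q$ to the left of $z$, and meets $p$ to the right of $z$. For the half-arms below $z$, the line must pass strictly above $z$.

**Lemma 8.** Let $z$ be an interior joint of a full $a$-arm and of a full $b$-arm, and let $z$ lie on a $c$-arm and a $d$-arm. Let $Q$ and $P$ be internal subsets of the left and right half-arms of length $t$, both above $z$ or both below $z$. If $g(P)+g(Q)>t$, then some $p\in P$ and $q\in Q$ are linked.

*Proof.* Suppose they are above $z$. Let $W=b^-(z,t)$, and let $W_P$ consist of the members of $W$ that meet a member of $P$. Then $(W\setminus W_P)\cup P$ is a stack.

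After trimming, it is a $b$-stack followed by a $c$-stack. Its bottom is longest on the left, and one of its two ends is longest on the right. So it is itself a $b$-stack or a $c$-stack. Both $h_b$ and $h_c$ vary by at most $t+o(1)$ on it, so its weight is at most $t$. Since $g(W)=t$, we get $g(W_P)\ge g(P)$.

In the same way $g(W_Q)\ge g(Q)$. Hence some $w\in W$ meets both a set $p\in P$ and a set $q\in Q$. These intersections lie to the right and to the left of $z$, respectively. By convexity, the segment joining them lies in $w$, and so passes below $z$. ∎

## 5. Arms have no jumps

From now on we use the coordinates of the relevant group. Call $[-\eta,0]$ and $[1,1+\eta]$ the left and right *windows*. Over $[0,1]$ the cores of a stack are ordered. Therefore their gaps at $0$, their gaps at $1$, and the distances $|st|$ all add up along the stack. By convexity,
$$s'\prec s\prec s''\ \Longrightarrow\ s\text{ lies within vertical distance }2|s's''|\text{ of each of }f_{s'},f_s,f_{s''}.\tag{4}$$
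Over $[0,1]$ this is clear. A point of $s$ in a window is handled by joining it to a point of $s$ over the far end of $[0,1]$.

**Lemma 9.** Almost surely, the $c$-arm and the $d$-arm of a star have the following property. For all reals $t,\kappa>0$ there is a real $\epsilon>0$ with $|z^{-\epsilon}z^{\epsilon}|\le\kappa|zz^{\pm t}|$.

*Proof.* By symmetry, suppose this fails with positive probability for the $d$-arm, the joint $z^{-t}$, and fixed $t,\kappa$. Call a real number $u$ a *jump* if
$$|z^{u_1}z^{u_2}|\ge\kappa|z^{u_0}z^{u_1}|\quad\text{for all reals }u-t<u_0<u_1<u<u_2.$$
The jumps form a closed set, which contains $0$ with positive probability. Call an interior member *stable* if its position is a Lebesgue density point of the set of jumps. By (P1), the weighted root is stable with positive probability. By (P2), it almost surely has the $a$-arm and $b$-arm required by Lemma 8.

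Let $z$ be stable and let $\epsilon>0$ be a small real. The *cluster* $J_\epsilon(z)$ consists of the members of $d^-(z,t)$ strictly between $z^{-t+\epsilon}$ and $z^{-\epsilon}$. Let $m$ be the core of $z^{-\epsilon}$, and put $\zeta=2|z^{-t+\epsilon}z^{-\epsilon}|$. By (4), the members of the cluster lie within $\zeta$ of $m$ and have thickness at most $\zeta$.

For $x\in\{0,1\}$, let $G_x>0$ be the height above $m$ of the lowest point of $z$ over $x$. There are infinitely many jumps between $z^{-\epsilon}$ and $z$. Passing each one multiplies the distance from $z^{-t+\epsilon}$ by at least $1+\kappa$. Hence
$$\max(G_0,G_1)\gg\zeta.\tag{5}$$
Since $g(J_\epsilon(z))=t-2\epsilon$, Lemma 8 also gives:

$(*)$ On any $c$-arm through $z$, almost every member of $c^-(z,t)$ is linked to a member of some cluster $J_\epsilon(z)$.

Write $\operatorname{sl}$ for slope. Call a staggered pair $s\prec s'$ *hooked* if there is a line $w$, passing strictly below $s$, such that:

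- for type $d$: $w$ meets $s'$ to the left of $s$, and $\operatorname{sl}(w)\ge \operatorname{sl}(f_s)-\theta_s$;
- for type $c$: $w$ meets $s'$ to the right of $s$, and $\operatorname{sl}(w)<\operatorname{sl}(f_s)-\theta_s$.

If $p$ and $q$ are linked above $z$, then one of them is hooked to $z$.

In each of two cases we will find a real $\sigma>0$ with the following property. For every standard integer $M$ there are $M$ stacks, each of weight at least $\sigma/2$, whose union is a stack on which every label varies by at most $2t$. This contradicts Lemma 7.

**Case 1.** *With positive probability, the weighted root $z$ is stable and the set $H(z)$ of members of $d^-(z,t)$ hooked to $z$ has positive weight.*

Choose a real $\sigma>0$ and an internal set, of positive probability, of such rooted arms with $g(H(z))\ge\sigma$. By (P2), their roots form a set $Z$ of positive measure. Fix one such arm for each root. Apply (P3) to $Z$ with $\tau=c$, and sample $M$ members by weight.

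Let $z'\prec z$ be two of them. It suffices to show that, almost surely, any $s\in H(z)$ and $s'\in H(z')$ that lie in clusters are disjoint.

By $(*)$, choose $\epsilon$ so that $s\in J_\epsilon(z)$, $s'\in J_\epsilon(z')$, and $z'$ is linked to a member of $J_\epsilon(z)$. Use primes for the data of $z'$, and shear so that $m=0$.

The hook line $w$ of $s$ has height at most $2\zeta$ in the left window, and it meets $z$ there, over some $x_0$. Convexity of $z$ gives $G_0\le2\zeta+\eta G_1$. So $G_1\gg\zeta$ by (5). Likewise $G_1'\gg\zeta'$.

The linking line passes above $z$ and has height at most $\zeta$ somewhere in the right window, so it is decreasing. Thus $z'$ has a point of height at least $G_1$ to the left of $x_0$. This point is above $w$, whereas over $x_0$ the set $z'$ is below $w$. By convexity, $z'$ stays below $w$ to the right of $x_0$, and over $1$ it has height at most $-G_1$.

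So $s'\prec z'\prec s$, and $s,s'$ can meet only in the right window. Suppose they do. Put $\alpha=-m'(0)$ and $\beta=-m'(1)$. Since $\beta\ge G_1+G_1'\gg\zeta+\zeta'$, this meeting forces $\alpha\gg\beta$.

In the left window, $z'$ has a point of positive height. It also has a point there on the hook line of $s'$, of height at most $-(1-o(1))\alpha$. Its core lies between those of $s'$ and $s$ over $[0,1]$, so has slope $O(\alpha)$. Hence $\theta_{z'}\ge\alpha/3$. On the other hand,
$$|s'z'|+|z's|=|s's|=(1+o(1))\alpha,\qquad \theta_s,\theta_{s'}\ll\alpha.$$
So $B(s)$ and $B(s')$ are disjoint and lie in $B(z')$. This contradicts (F3), so $s$ and $s'$ are disjoint.

**Case 2.** *Case 1 does not hold.*

By Fubini's theorem, for almost every weighted root $z$, almost no stable member of $d^+(z,t)$ is hooked to $z$. If $z$ is itself stable, it sits at a density point of the jumps, and so
$$u^{-1}\,g\{s\in d^+(z,u): s\text{ is hooked to }z\}\to0\quad\text{as the real }u\to0.\tag{6}$$
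Take an internal set, of positive probability, of such rooted arms with stable roots. Let $Z$ be the set of their roots.

Call $z$ *$\sigma$-rich* if it lies on a $c$-arm on which the set $H(z)$ of members of $c^-(z,t)$ hooked to $z$ has weight at least $\sigma$. We claim that almost every $z\in Z$ is $\sigma$-rich for some real $\sigma>0$.

If not, (P3) gives a subset $Y$ of a $c$-arm that has positive weight and consists of exceptions. The distribution of $h_c$ on $Y$ is dominated by Lebesgue measure. Hence, for almost every $z\in Y$, the ratio $g(Y\cap c^+(z,u))/u$ has a positive limit as $u\to0$. By (6) and Lemma 8, a positive weight of $Y\cap c^+(z,u)$ is hooked to $z$ when $u$ is small. By Fubini's theorem, some member of $Y$ is rich. This contradiction proves the claim.

By (P2), there is therefore a real $\sigma>0$ such that some $d$-arm carries a positive weight of stable $\sigma$-rich members of $Z$. Choose $M$ of them, at distinct positions in an interval shorter than $t$.

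Let $z'\prec z$ be two of these, and let $q\in H(z)$ and $q'\in H(z')$. By $(*)$, we may assume that $q$ is linked to some $s\in J_\epsilon(z)$, and that $z'\in J_\epsilon(z)$. It suffices to show that $q$ and $q'$ are disjoint.

Shear so that $f_q=0$. The hook line $w$ of $q$ is decreasing, and it meets $z$ at a point $(x_0,y_0)$ in the right window with $y_0<-\theta_q$. Let $U$ be the height of the lowest point of $z$ over $0$. Since $z$ has positive height over $[0,1]$, convexity gives $U\gg\theta_q$. It also shows that the lowest point of $z$ over $1$ has height at most $\eta U$. In particular:

$(**)$ In the left window, $q$ lies below the line through the points $(0,U)$ and $(x_0,y_0)$ of $z$.

The linking line passes above $z$ and has height at most $\theta_q$ somewhere in the left window, so it is increasing. Thus $s$ has a point of height at least $U$ in the right window. Over $1$, however, $s$ has height below $\eta U$. By convexity, over $0$ it lies at a depth $\gg U$. Since $s$ is within $\zeta$ of $m$, we get
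$$G_0+\zeta\gg U,\qquad m(1)\ge-\zeta-\eta G_0,\qquad G_1\le\eta U+\zeta+\eta G_0.$$
Together with (5), this gives $G_0\gg\zeta+U$. So $m(0)=-(1+o(1))G_0$ and $m(1)=o(G_0)$, and $m$ is increasing.

The joint $z^{-\epsilon}$ is below $z$ and longer on the right, so $m(x_0)<w(x_0)$. Hence $m<w$ to the left of $x_0$, and $q$ lies above $m$. Over $[0,1+\rho_q]$, the set $q'$ lies below $z'$, which lies below $m$. So $q$ and $q'$ do not meet there.

In the left window, $(**)$ applied to $q'$ and $z'$ puts $q'$ below $m+2\zeta$. This is below $-G_0/2$, and hence below $q$. So $q$ and $q'$ are disjoint. ∎

## 6. The two staggered arms behave alike

Call a disjoint pair an **$L$-pair** if the gap between its cores at $0$ is $\ll$ the gap at $1$. Call it an **$R$-pair** if the reverse holds. In an $L$-pair $s\prec s'$, the slope of $f_{s'}-f_s$ is $(1+o(1))|ss'|$.

On each half-arm, now measure positions positively, away from $z$. Call $t>0$ a *continuity point* if for every real $\kappa>0$ there is a real $\epsilon>0$ with $|z^{t-\epsilon}z^{t+\epsilon}|\le\kappa|zz^t|$. By Lemma 9, (P1) and Fubini's theorem, almost surely almost every $t$ is a continuity point of all four left and right half-arms.

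At such a point, (4) shows that every member at position $t$ lies within $o(|zz^t|)$ of the core of $z^t$. We call the position $L$ or $R$ if $(z,z^t)$ is such a pair. This does not depend on the choice of $z^t$.

A member of a left half-arm is *stabbed* if the line $f_z$ meets it to the left of $z$. Define this symmetrically for right half-arms. At continuity points, stabbed members of left half-arms have $L$-positions, and stabbed members of right half-arms have $R$-positions.

**Lemma 10.** Almost surely, the following statements and their mirror images hold, both for the two half-arms above the centre $z$ of a star and for the two below it.

(i) For almost every $t$, the position $t$ is $L$ on both half-arms or $R$ on both.

(ii) Almost every member of the left half-arm at an $L$-position is stabbed.

(iii) For almost every $L$-position $t$, any joints $q^t$ and $p^t$ at position $t$, on the left and right half-arm respectively, satisfy
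$$|zp^t|\ll|zq^t|\,(\ell_{q^t}-\ell_z).$$

*Proof.* Over $[0,1]$, a linking line lies on the opposite side of $f_z$ from the two linked sets. It stays on that side in at least one window. So in every linked pair, one of the two sets is stabbed.

By Lemma 8, the stabbed members of the two half-arms of length $t$ therefore have total weight at least $t$. Let $L(\cdot)$ and $R(\cdot)$ denote the measures of the $L$-positions and $R$-positions in $[0,t]$. We obtain
$$L(d^+)+R(c^+)\ge t,\qquad L(c^-)+R(d^-)\ge t.\tag{7}$$

By (P1), $\mathbb E\,R(d^-)=\mathbb E\,R(d^+)$ and $\mathbb E\,L(c^-)=\mathbb E\,L(c^+)$. No position is both $L$ and $R$. So the sum of the left sides in (7) has expectation at most $2t$.

Thus, almost surely, all the inequalities used are equalities for every rational $t$. This gives (ii), and shows that almost every position is $L$ or $R$. Differentiating the equalities in (7) with respect to $t$ gives (i).

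For (iii), let $t$ be a continuity point. Assume the half-arms are above $z$ and $f_z=0$. For a small real $\epsilon$, the members of the right half-arm at positions in $[t-\epsilon,t]$ have height at least $|zp^t|/2$ in the right window. By Lemma 8, one of them is linked to some $q$ lying between $z$ and $q^t$.

The linking line $w$ is negative on $[0,1]$, so $\operatorname{sl}(w)\ge|zp^t|/(2\eta)$. It meets $q$ in the left window at height at most $-\operatorname{sl}(w)$. The segment from that point to $(1,f_q(1))$ lies in $q$, so it has positive height over $-\ell_z$. Therefore
$$\operatorname{sl}(w)\le f_q(1)(\ell_q-\ell_z)\le|zq^t|(\ell_{q^t}-\ell_z).\qquad∎$$

## 7. Too many disjoint sets

Call a real $t\in(0,1]$ *good* if (i) and (iii) of Lemma 10, and their mirror images, hold almost surely at $t$. Almost every $t$ is good. The point of the next lemma is that the weight it finds does not shrink with $t$.

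**Lemma 11.** Let $t$ be good. On the $c$-arm or $d$-arm of a star, take joints $v_0,v_1$ at prescribed positions differing by $t$, with $v_0$ longer on the left. Almost surely, if they form an $L$-pair, there is an internal stack of weight at least $1/3$ whose members:

- lie strictly above the lower core and strictly below the upper core of the pair;
- lie over $x\ge-\ell_{v_1}$;
- have all their labels within $9$ of those of $v_0$.

*Proof.* Define $v_2,v_3,\dots$ as follows; we use only finitely many. Complete the arm containing $v_{k-1}$ and $v_k$ to a star at $v_k$, as in (P1). The joint $v_{k-1}$ lies on a left half-arm, above or below $v_k$. Let $v_{k+1}$ be the joint at position $t$ on the right half-arm on the same side of $v_k$. Almost surely, all these stars satisfy Lemmas 9 and 10, including at position $t$.

Let $S_k$ be the stretch of arm from $v_k$ to $v_{k+1}$. Put $D_k=|v_kv_{k+1}|$ and $\ell_k=\ell_{v_k}$. By Lemma 10, all consecutive pairs are $L$-pairs, and
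$$D_k\ll D_{k-1}(\ell_{k-1}-\ell_k).\tag{8}$$

Call a joint $q$ of $S_{k-1}$ *steep* if it has positive position relative to $v_k$, it forms an $L$-pair with $v_k$, and $|v_kq|\gg D_k$. For example, $v_{k-1}$ is steep.

**Claim.** If $q$ is a steep joint of $S_{k-1}$ and $i\ge k+1$, then every member strictly between $v_i$ and $v_{i+1}$ lies strictly on one side of the line $f_q$, namely the side occupied by $v_k$ over $[0,1]$.

*Proof of the claim.* Write $z=v_k$ and $p=v_{k+1}$. Assume that $p,q$ are above $z$ and that $f_z=0$. Put
$$\Delta=D_k(\ell_z-\ell_p),\qquad \gamma_p=f_p(-\ell_p),\qquad\gamma_q=f_q(-\ell_z)>0.$$
By (4) and (8), the members in question lie within $o(\Delta)$ of $f_p$, over $x\ge-\ell_p$. It suffices to prove
$$\gamma_p\le\gamma_q+2\Delta.\tag{9}$$
Indeed, $\operatorname{sl}(f_q)\gg D_k\ge\operatorname{sl}(f_p)$, so (9) gives, for $x\ge-\ell_p$,
$$f_p(x)+\Delta\le\gamma_q+3D_k(x+\ell_z)<f_q(x).$$

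Let $p^u$ and $q^u$ denote joints at position $u$ on the right and left half-arms at $z$. By Lemma 9, $|zp^\epsilon|\le D_k/2$ for all small real $\epsilon$. The members between $z$ and $p^\epsilon$ then form $L$-pairs with $p$. By Lemma 10(ii) for the star at $p$, the line $f_p$ meets one of them over $[-\ell_z,-\ell_p]$. By (4), it does so at height at most $2|zp^\epsilon|$. Hence
$$\gamma_p\le2|zp^\epsilon|+\Delta\quad\text{for all small real }\epsilon>0.\tag{10}$$

Suppose first that some position $u<t$ on the right half-arm is $R$. Then
$$\gamma_p\ge f_{p^u}(-\ell_p)=(1+o(1))|zp^u|.$$
By Lemma 9, we can choose $\epsilon$ with $|zp^\epsilon|\le\gamma_p/4$. Now (10) gives $\gamma_p\le2\Delta$.

Otherwise almost every position below $t$ is $L$. Choose a small such $\epsilon$ at which Lemma 10(iii) holds and $|zq^\epsilon|\le|zq|/3$. The function $f_q-f_{q^\epsilon}$ is positive at $-\ell_{q^\epsilon}$ and has slope at least $|zq^\epsilon|$. Also $f_{q^\epsilon}(-\ell_z)>0$. Therefore
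$$\gamma_q\ge|zq^\epsilon|(\ell_{q^\epsilon}-\ell_z)\gg|zp^\epsilon|,$$
and (10) gives (9) again. This proves the claim.

A *tail* of $S_j$ is the set of members strictly between $v_j$ and a steep joint $q$ of $S_j$. Such a member is disjoint from every member of a tail of $S_i$ with $i\ge j+2$. To see this, note that the first is shorter than $q$ on the right and the second is shorter than $q$ on the left. So the projection of $q$ contains the common part of their projections. There the line $f_q$ separates them, by the claim.

Next, for each $k\ge1$, one of $S_{k-1}$ and $S_k$ has a tail of weight at least $t/3$. At the star of $v_k$, choose $u\in(t/3,2t/3)$ at which Lemma 10 holds. There are two possibilities.

- If $|p^uv_{k+1}|\ge D_k/2$, then $p^u$ is a steep joint of $S_k$. Its tail has weight $u$.
- Otherwise $|v_kp^u|\ge D_k/2$, so the position $u$ is $L$. By Lemma 10(i) and (iii), $q^u$ is a steep joint of $S_{k-1}$. Its tail has weight $t-u$.

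Choose such a tail for each $k=4,7,\dots,3\lceil1/t\rceil+1$. The indices of the chosen stretches are at least $3$ and differ by at least $2$. So the union of the tails is a stack of weight at least $1/3$, and it lies over $x\ge-\ell_1$.

The claim for $(k,q)=(1,v_0)$ and $(k,q)=(2,v_1)$ places this stack between the two cores, since $v_0$ and $v_2$ are on the same side of $v_1$. The total distance travelled is at most $(3\lceil1/t\rceil+2)t\le8$. This gives the bound on the labels, after a null set is discarded. ∎

**Proof of Proposition 4.** Fix a large standard integer $M$. Choose $M^2+1$ reals in $[0,1]$ all of whose differences are good, and take the joints at these positions on the $d$-arm of a star. Almost surely, every pair of them is an $L$-pair or an $R$-pair, and Lemma 11 or its mirror image applies to it.

By the Erdős–Szekeres theorem, some $M+1$ of these joints, $z_0\prec\dots\prec z_M$, have cores with monotone slopes. After reflecting if necessary, the slopes increase, so all their pairs are $L$-pairs.

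Let $J_i$ be the stack that Lemma 11 gives for $z_{i-1},z_i$. For $i<j$, a common point of a member of $J_i$ and a member of $J_j$ would lie strictly below $f_{z_i}$ and strictly above $f_{z_{j-1}}$. It would also lie over $x\ge-\min(\ell_{z_i},\ell_{z_{j-1}})$, where $f_{z_i}\le f_{z_{j-1}}$. So there is no such point.

Thus $J_1\cup\dots\cup J_M$ is a stack of weight at least $M/3$ on which every label varies by at most $20$. For large $M$ this contradicts Lemma 7. This proves Proposition 4, and with it Theorem 1. ∎
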